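\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\def\k{\Bbbk}\def\ot{\otimes}\def\op{\oplus}
\def\m{\mathfrak m}\def\cO{\mathcal O}\def\Z{\mathbb Z}
\def\La{\Lambda}\def\wt{\widetilde}
\def\Hom{\operatorname{Hom}}\def\Def{\operatorname{Def}}
\def\Alg{\operatorname{Alg}}\def\rad{\operatorname{rad}}

\begin{document}
\title{\bf Rigid associative algebras with nonzero second Hochschild cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the completed local ring at a geometric point of any scheme of finite type over $\Z$ is the versal deformation ring of a finite dimensional algebra, with no smooth factor added. In particular there are rigid algebras with nonzero second Hochschild cohomology in characteristic zero, the case left open by Gerstenhaber and Schack \cite{GS}. One such algebra has dimension 28. When the characteristic is not 2, we realize the same rings by local Frobenius algebras. It follows that a nilpotent algebra can be rigid in the variety of all associative algebras.
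\end{abstract}

\maketitle

\section*{Introduction}

Let $\k$ be an algebraically closed field and let $A$ be an associative algebra of dimension $n$. Call $A$ {\it rigid} if all its deformations over $\k[[t]]$ are trivial and its orbit is open in the scheme $\Alg_n$ of associative multiplications on $\k^n$. Both properties hold when $HH^2(A,A)=0$, a fact which goes back to Gerstenhaber \cite{G}. The converse question is as old as the theory. Richardson \cite{Ri} found complex Lie algebras which are rigid and have nonzero second cohomology. Gerstenhaber and Schack \cite{GS} found associative examples in positive characteristic, and left the case of characteristic zero open. We know of no solution of that case since. The parallel question for compact complex manifolds was answered by Bauer and Pignatelli \cite{BP}.

The deformations of $A$ are governed by a complete local ring $\cO_A$ with tangent space $HH^2(A,A)$, the {\it versal deformation ring} (see Section \ref{s1}). We therefore look for an algebra such that $\cO_A$ is artinian and different from $\k$. Many moduli spaces are known to have arbitrary singularities up to a smooth factor \cite{Mn,Va}, or up to retraction \cite{J}. Statements of that kind do not produce rigid objects, since a single extra parameter destroys rigidity. We need to control the whole ring.

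Our construction has a parallel in a theorem of He, Van Oystaeyen and Zhang \cite[Theorem A]{HVZ}. Let $B=T_S(M)/(R)$ be a Koszul algebra over a possibly nonsemisimple ring $S$, whose relations have no overlaps. They show that a perturbation of $R$ by constant terms is flat exactly when it respects the $S$-bimodule structure. We consider perturbations which preserve the degree. The bimodule condition is then nonlinear. For semisimple $S$ it still defines a smooth space, but for a suitable hereditary $S$ it expresses arbitrary incidences between points and lines. This gives the following result (cf. Theorem \ref{thmA} and Example \ref{ex28}).

\medskip
\noindent{\bf Theorem A.} {\it Let $X$ be an affine scheme of finite type over $\Z$, and let $\cO$ be the completed local ring of $X_\k$ at a $\k$-point. Then $\cO\cong\cO_B$ for a finite dimensional algebra $B$. In particular, rigid algebras with $HH^2(B,B)\neq0$ exist in every characteristic. There is one of dimension $28$.}
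\medskip

These algebras have many idempotents, which persist under deformation and exclude most unwanted parameters. For local algebras this method is not available. It is not even clear that a local algebra other than $\k$ can be rigid. For Lie algebras, the conjecture named after Vergne \cite{Ve} says that no nilpotent algebra of dimension greater than one is rigid. Grunewald and O'Halloran \cite{GO} conjectured further that every such algebra is a proper degeneration.

In \cite[Section 4]{HVZ}, Gorenstein duality attaches an automorphism to the relations, and a deformation has to be compatible with it. In Section \ref{s3} we let the Nakayama automorphism of a Frobenius algebra play a similar role, in place of the idempotents. We obtain the following result (cf. Theorem \ref{thmB}).

\medskip
\noindent{\bf Theorem B.} {\it Assume $\operatorname{char}\k\neq2$, and let $\cO$ be as in Theorem A. Then $\cO\cong\cO_A$ for a graded local Frobenius algebra $A$ with $(\rad A)^5=0$.}
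\medskip

Section \ref{s4} contains the consequences. We show that $\Alg_n$ has generically nonreduced components in characteristic zero. We also show that the associative analogues of the two conjectures above are false, already in dimension 7 (cf. Corollary \ref{cor2} and Example \ref{ex8}).

Throughout, $\k$ is algebraically closed and $\ot$ means $\ot_\k$. Algebras are associative. They are unital, except for the nilpotent algebras of Section \ref{s4}. Paths in a quiver are composed from left to right.

\section{Deformation rings and configurations}\label{s1}

A {\it test ring} is a finite dimensional commutative local $\k$-algebra $\La$, and $\m$ denotes its maximal ideal. The group $1+\m$ is uniquely divisible by every integer which is invertible in $\k$. A matrix over $\La$ has {\it constant rank} if its image is a direct summand. Equivalently, its minors of size $r+1$ vanish, where $r$ is its rank modulo $\m$. A block diagonal matrix has constant rank if and only if each block does. To {\it rescale} means to multiply by an element of $1+\m$.

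\subsection{Versal deformation rings}
Let $A$ be a finite dimensional algebra. A {\it deformation} of $A$ over $\La$ is a $\La$-algebra $\wt A$, free as a module, together with an isomorphism $\wt A/\m\wt A\cong A$. Two deformations are {\it equivalent} if some isomorphism between them induces the identity of $A$. Let $\Def_A(\La)$ be the set of equivalence classes. Then $\Def_A(\k[\varepsilon])=HH^2(A,A)$, where $\varepsilon^2=0$.

The functor $\Def_A$ has a hull in the sense of Schlessinger \cite{Sc}. This is a complete noetherian local ring $\cO_A$, unique up to isomorphism, with a smooth morphism $\Hom(\cO_A,-)\to\Def_A$ which is bijective on $\k[\varepsilon]$. The next two lemmas are standard. We prove them in the form needed later.

\begin{lem}\label{hull}
Let $\cO$ be a complete noetherian local $\k$-algebra with residue field $\k$. Assume that a morphism $\Hom(\cO,-)\to\Def_A$ is surjective on every test ring and injective on $\k[\varepsilon]$. Then $\cO\cong\cO_A$.
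\end{lem}
\proof By smoothness the morphism is induced by a homomorphism $\cO_A\to\cO$. This homomorphism is bijective on tangent spaces, hence surjective. Let $\mathfrak n$ and $\mathfrak n_A$ be the maximal ideals, and let $l\ge2$. The versal deformation over $\cO_A/\mathfrak n_A^l$ is induced by a homomorphism $\cO/\mathfrak n^l\to\cO_A/\mathfrak n_A^l$. This is again bijective on tangent spaces, hence surjective. So the two quotients have the same dimension for all $l$, and $\cO_A\to\cO$ is an isomorphism. \qed

\begin{lem}\label{rigid}
Let $n=\dim A$, and let $e$ be the dimension of the space of Hochschild $2$-coboundaries. The completed local ring of $\Alg_n$ at $A$ is $\cO_A[[s_1,\dots,s_e]]$. If $\cO_A$ is artinian, then $A$ is rigid.
\end{lem}
\proof A $\La$-point of $\Alg_n$ lifting $A$ is a deformation together with a lifted basis. Bases lift along surjections of test rings, so forgetting the basis is a smooth morphism to $\Def_A$. On tangent spaces it is the map from cocycles to cohomology. This gives the first assertion.

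Assume that $\cO_A$ is artinian. Then only one irreducible component of $\Alg_n$ passes through $A$, and it has dimension $e$. The differential of the orbit map $GL_n\to\Alg_n$ has rank $e$. Hence the orbit is open, and the map from $GL_n$ onto the reduced orbit is smooth. A $\k[[t]]$-point of $\Alg_n$ through $A$ factors through the reduced orbit. It therefore lifts to a point of $GL_n$ through the identity, and so defines a trivial deformation. \qed

\subsection{Configurations of points and lines}
A {\it configuration} consists of finitely many nonzero vectors $v_i\in\k^3$ ($i\in I$), finitely many nonzero linear forms $\ell_j$ on $\k^3$ ($j\in J$), and a set $Z\subseteq I\times J$ such that $\ell_j(v_i)=0$ for $(i,j)\in Z$. We regard the $v_i$ as points and the $\ell_j$ as lines of the projective plane. Repetitions are allowed, and so are incidences not listed in $Z$. Put $p_{ij}=\ell_j(v_i)$.

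A {\it lifting} over $\La$ consists of lifts $\wt v_i$ and $\wt\ell_j$ with $\wt\ell_j(\wt v_i)=0$ for $(i,j)\in Z$. Two liftings are {\it similar} if they differ by rescaling the vectors and forms and by an element of $GL_3(\La)$ congruent to $1$.

The following proposition rests on von Staudt's constructions. It is a local version of the scheme theoretic form of Mn\"ev's theorem due to Kapovich and Millson \cite{KM}.

\begin{prop}\label{staudt}
Let $\cO$ be as in Theorem A. There is a configuration with the following properties.

{\rm(i)} The $v_i$ span $\k^3$ and the $\ell_j$ span its dual. The bipartite graph on $I\sqcup J$ with edges $\{(i,j):p_{ij}\ne0\}$ is connected.

{\rm(ii)} There is a lifting over $\cO$ which induces, for every test ring $\La$, a bijection from $\Hom(\cO,\La)$ to the set of similarity classes of liftings over $\La$.
\end{prop}
\proof Write each equation of $X$ as an equality of polynomials with nonnegative coefficients, and introduce a variable for every intermediate sum and product. Then $X$ is defined by equations
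\begin{equation}\label{eq1}
t_d=t_at_b+t_c
\end{equation}
in variables $t_2,\dots,t_r$ and constants $t_0=0$, $t_1=1$. Give the variables their values at the chosen point.

Start from the frame
$$D_0=(0,0,1),\quad D_1=(1,1,1),\quad P=(1,0,0),\quad Q=(0,1,0).$$
Write $(x,y)$ for $(x,y,1)$. Whenever we add a join or a meet, we put its two defining incidences in $Z$. Add the diagonal $D_0D_1$ and the line at infinity $PQ$. For $l\ge2$ add the point $D_l=(t_l,t_l)$, and put its incidence with the diagonal in $Z$. Add all lines $D_lQ$ and $D_lP$, and all their meets $(t_l,t_{l'})=D_lQ\cap D_{l'}P$.

For each equation (\ref{eq1}), join $D_0$ to $(1,t_a)$, meet this line with $PQ$, and join the resulting point to $(0,t_c)$. This is the line $y=t_ax+t_c$. Put its incidence with the point $(t_b,t_d)$ in $Z$.

The same formulas define a lifting over $\cO$. Conversely, consider a lifting over $\La$. After a similarity the frame is the standard one and $\wt D_l=(\wt t_l,\wt t_l)$. The $\wt t_l$ are uniquely determined, since only scalar matrices preserve the frame up to rescaling. Every join or meet above involves two objects which are distinct over $\k$, so its lift is determined up to rescaling. The remaining incidences say that the $\wt t_l$ satisfy (\ref{eq1}). This proves (ii).

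The lines $D_0Q$, $D_0P$, $PQ$ are linearly independent, and none contains $D_1$. So every point is joined in the graph to one of these lines, and hence to $D_1$. Every line misses some point of the frame. This proves (i). \qed

\begin{rem}\label{matrix}
A lift of $(p_{ij})$ of constant rank factors through $\La^3$, uniquely up to $GL_3(\La)$. Hence similarity classes of liftings correspond to lifts $(\wt p_{ij})$ of constant rank which vanish on $Z$, taken up to rescaling of rows and columns.
\end{rem}

For the rest of the paper we fix $\cO$ and a configuration as in Proposition \ref{staudt}.

\section{Quadratic algebras without overlaps over a nonsemisimple ring}\label{s2}

\subsection{The algebra of a configuration}
Consider the quiver with vertex set $\{0,*\}\sqcup I\sqcup J$ and arrows
$$0\xrightarrow{\ \alpha_i\ }i\xrightarrow{\ \beta_i\ }*\xrightarrow{\ \gamma_j\ }j\qquad(i\in I,\ j\in J).$$
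Let $T$ be its path algebra modulo the relations $\beta_i\gamma_j=0$ for $(i,j)\in Z$. Give $\alpha_i$ and $\beta_i$ degree 1, and give $\gamma_j$ degree 0. Then $S=T_0$ is hereditary, and $T=T_S(M)$ with $M=T_1$. We have $M\ot_SM\ot_SM=0$. The bimodule $T_2=M\ot_SM$ has as a basis the paths $\alpha_i\beta_i$, together with the paths $\alpha_i\beta_i\gamma_j$ for $(i,j)\notin Z$.

Make $E=\k^3\op\bigoplus_j\k\epsilon_j$ an $S$-bimodule by
$$e_0Ee_*=\k^3,\qquad e_0Ee_j=\k\epsilon_j,\qquad v\gamma_j=\ell_j(v)\epsilon_j\quad(v\in\k^3).$$
Since $\ell_j(v_i)=0$ on $Z$, there is a surjective bimodule morphism $T_2\to E$ with $\alpha_i\beta_i\mapsto v_i$. Let $R$ be its kernel, and set
$$B=T_S(M)/(R)=S\op M\op E.$$
In the same way, a lifting of the configuration over $\La$ defines a sub-bimodule of $\La\ot T_2$.

The bimodule $M$ is not projective over $S$, so the theorem of \cite{HVZ} does not apply to $B$. The analogue we need can be checked directly.

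\begin{lem}\label{bimod}
Let $\wt R$ be a direct summand of the $\La$-module $\La\ot T_2$ which lifts $R$. The following are equivalent:

{\rm(i)} $(\La\ot T)/(\wt R)$ is a deformation of $B$;

{\rm(ii)} $\wt R$ is a sub-$S$-bimodule;

{\rm(iii)} $\wt R$ is defined by a lifting of the configuration.
\end{lem}
\proof Since $T_3=0$, the ideal $(\wt R)$ is the sub-bimodule generated by $\wt R$. The quotient is free of rank $\dim B$ if and only if this ideal equals $\wt R$. So (i) and (ii) are equivalent. Clearly (iii) implies (ii).

Assume (ii), and let $\wt E=(\La\ot T_2)/\wt R$. The modules $\wt Ee_*$ and $\wt Ee_j$ are free of ranks 3 and 1. Choose bases lifting those of $E$. The image of $\alpha_i\beta_i$ is a lift $\wt v_i$, and right multiplication by $\gamma_j$ is a lift $\wt\ell_j$. The relations $\beta_i\gamma_j=0$ give $\wt\ell_j(\wt v_i)=0$ on $Z$. This lifting defines $\wt R$. \qed

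\subsection{The deformation ring}
We now show that $B$ has no other deformations.

\begin{thm}\label{thmA}
The versal deformation ring of $B$ is $\cO$.
\end{thm}
\proof Let $\wt B$ be a deformation over $\La$. Lift the vertices to orthogonal idempotents. Each Peirce component $e_u\wt Be_{u'}$ is free of rank $\dim e_uBe_{u'}$. Lift the arrows inside these components. For $(i,j)\in Z$ we have $e_i\wt Be_j=0$, so the lifts define a surjection $\La\ot T\to\wt B$. By comparing ranks, it is bijective on all Peirce components outside $\La\ot T_2$. Its kernel is thus a direct summand of $\La\ot T_2$ lifting $R$. By Lemma \ref{bimod}, $\wt B$ comes from a lifting of the configuration.

Similar liftings give equivalent deformations. Conversely, suppose that two liftings give equivalent deformations. Any two lifts of the vertices are conjugate by a unit congruent to 1. So we may assume that the equivalence fixes the vertices. Each arrow spans its Peirce component, so the equivalence rescales the arrows. Its action on the components $e_0\wt Be_*$ and $e_0\wt Be_j$ then shows that the liftings are similar. The theorem follows from Proposition \ref{staudt} and Lemma \ref{hull}. \qed

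\medskip
For $\cO=\k[t]/(t^2)$ there is a much smaller algebra.

\begin{exa}\label{ex28}
Take the quiver with vertices $0,\dots,6$ and arrows
$$a:0\to2,\quad b:1\to2,\quad u:2\to3,\quad v:3\to4,\quad y:2\to4,\quad x,z:4\to5,\quad c:5\to6.$$
For $t\in\m$ with $t^2=0$, let $B_t$ be its path algebra over $\La$ modulo
$$vx=0,\quad xc=0,\quad bu=0,\quad yx=uvz,\quad auv=t\,ay,\quad ayzc=0.$$
We claim that $B_t$ is free of rank 28, with a basis formed by the seven vertices and
\begin{gather*}
a,\ au,\ ay,\ ayz;\qquad b,\ by,\ byz,\ byzc;\qquad u,\ uv,\ y,\ yx,\ yz,\ yzc;\\
v,\ vz,\ vzc;\qquad x,\ z,\ zc;\qquad c.
\end{gather*}
For the paths which avoid the vertex 0, apply the diamond lemma \cite{Be} with the rule $yx\to uvz$. The overlap $yxc$ gives the one further relation $uvzc=0$, and then all ambiguities resolve.

The paths starting with $a$ are spanned by the four listed ones. These are independent, because the rules
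$$a\cdot u=au,\quad a\cdot y=ay,\quad au\cdot v=t\,ay,\quad ay\cdot x=t\,ayz,\quad ay\cdot z=ayz,\quad ayz\cdot c=0$$
define a right module on the free $\La$-module with this basis. The condition $t^2=0$ is what makes $vx$ act as zero. This proves the claim.

Let $B_0$ be the algebra obtained for $\La=\k$, and let $\wt B$ be any deformation of it. Lift the vertices and arrows. The listed paths form a basis of $\wt B$. The vanishing of Peirce components gives $bu=0$ and $ayzc=0$. We normalize the other relations in turn.
\begin{itemize}
\item We have $vx=\lambda vz$ with $\lambda\in\m$. Replacing $x$ by $x-\lambda z$, we get $vx=0$.
\item We have $xc=\mu zc$. Then $0=vxc=\mu\,vzc$, so $\mu=0$.
\item After rescaling $y$ we have $uvz=yx+\kappa yz$. Then $0=buvzc=\kappa\,byzc$, so $\kappa=0$.
\item We have $auv=t\,ay$ with $t\in\m$. Then $0=auvx=t\,ayx=t\,auvz=t^2ayz$, so $t^2=0$.
\end{itemize}
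Hence $\wt B$ is equivalent to $B_t$. The deformation $B_\varepsilon$ is not trivial, since the product $(e_0B_te_3)(e_3B_te_4)$ is zero for $t=0$ and nonzero for $t=\varepsilon$. By Lemma \ref{hull}, $\cO_{B_0}\cong\k[t]/(t^2)$. By Lemma \ref{rigid}, the algebra $B_0$ is rigid, although $HH^2(B_0,B_0)\cong\k$.
\end{exa}

\section{Deformations of local Frobenius algebras}\label{s3}

A local algebra has no idempotents to lift. We will use instead the eigenspaces of the Nakayama automorphism. Its eigenvalues must be general enough to separate the relevant words. They must also be unable to move, since otherwise they would be parameters of deformation. We first formulate these two requirements, and then meet them for the given configuration.

\subsection{Twisted cyclic forms}
We use the familiar description of graded Frobenius algebras by multilinear forms (cf. \cite{AS,DV}). Let $F$ be the free algebra on a finite set of {\it letters}, let $d\ge3$, and let $\nu$ assign a nonzero scalar to each letter. A function $w$ on the words of length $d$ is {\it $\nu$-cyclic} if
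$$w(x_1\cdots x_d)=\nu(x_d)\,w(x_dx_1\cdots x_{d-1}).$$
We allow values in a test ring $\La$, and extend $w$ linearly, by zero on words of other lengths. Then
$$A(w)=(\La\ot F)/\{f:\ w(fg)=0\text{ for all }g\}$$
is a graded algebra. Its component of degree $l$ is isomorphic to the row space of the matrix $H_l(w)=(w(ss'))$, where $s$ and $s'$ run over the words of lengths $l$ and $d-l$.

Let $w\neq0$ have values in $\k$. Then $A(w)$ is a local Frobenius algebra, with Nakayama automorphism $x\mapsto\nu(x)x$. Let $\Gamma$ be the abelian group generated by the letters, with a relation $x_1+\dots+x_d=0$ whenever $w(x_1\cdots x_d)\ne0$. The class of a word in $\Gamma$ is its {\it weight}. The weight determines the length modulo $d$. Rotating a word $d$ times shows that $\nu$ is a character of $\Gamma$. We call $w$ {\it admissible} if
\begin{itemize}
\item[(A1)] there are at least three letters, and each occurs in a word $s$ with $w(s)\ne0$;
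\item[(A2)] $\Gamma$ is finite of order invertible in $\k$, and distinct letters have distinct weights;
\item[(A3)] $\nu$ is injective on the set of weights of words of length at most $d$.
\end{itemize}

Let $w$ be admissible. A {\it flat lift} of $w$ is a $\nu$-cyclic lift $\wt w$ over $\La$ such that all $H_l(\wt w)$ have constant rank. In this case $A(\wt w)$ is a deformation of $A(w)$, and rescaling the letters gives an equivalent deformation.

By (A1) and (A2), the rows of $H_1(w)$ are nonzero and have disjoint supports. So the letters are independent in $A(w)$, and the rank condition is automatic for $l=0,1,d-1,d$. Every $\nu$-cyclic function satisfies $(1-\nu(s))\wt w(s)=0$. By (A3), it is therefore supported on words of weight zero.

\subsection{Lifting the Nakayama grading}
The first step of the next proof is related to the theorem of Su\'arez-\'Alvarez \cite{Su} that the Nakayama automorphism acts trivially on Hochschild cohomology. We do not use that theorem.

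\begin{prop}\label{naka}
Let $w$ be admissible.

{\rm(i)} Every deformation of $A=A(w)$ is equivalent to $A(\wt w)$ for a flat lift $\wt w$.

{\rm(ii)} If two flat lifts over $\k[\varepsilon]$ give equivalent deformations, then they differ by rescaling the letters and rescaling the whole form.
\end{prop}
\proof (i) Let $\wt A$ be a deformation. Any lift of the Frobenius form of $A$ is nondegenerate on $\wt A$, and its Nakayama automorphism lifts that of $A$. The generalized eigenspaces over $\k$ of this automorphism define an algebra grading
$$\wt A=\bigoplus_{\lambda\in\k^\times}\wt A^{(\lambda)}.$$
Each $\wt A^{(\lambda)}$ is a free $\La$-module lifting the corresponding eigenspace of $A$. Lift each letter $x$ to $\wt A^{(\nu(x))}$, keeping its name. These lifts generate $\wt A$.

We use (A2), (A3) and the fact that the weight determines the length modulo $d$. They give the following.
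\begin{itemize}
\item $\wt A^{(\nu(x))}=\La x$ for every letter $x$.
\item $\wt A^{(1)}=\La1\op\La s$ for every word $s$ with $w(s)\neq0$.
\item A word of length $d$ and nonzero weight vanishes in $\wt A$, because its eigenvalue does not occur in $A$.
\end{itemize}

For a letter $x$, define $\rho_x:\wt A^{(1)}\to\La$ by $xh=\rho_x(h)x$. Let $s=x_1\cdots x_d$ have weight zero. If $x\ne x_d$, then $xx_1\cdots x_{d-1}$ has nonzero weight. Hence
\begin{equation}\label{eq2}
\rho_x(s)=0\quad\text{whenever $s$ does not end in $x$.}
\end{equation}
Given two letters $x,x'$, condition (A1) and cyclicity provide a word $s$ with $w(s)\neq0$ which ends in neither. Then $\ker\rho_x=\La s=\ker\rho_{x'}$. So all the $\rho_x$ have the same kernel $K$, which is free of rank one. By (\ref{eq2}), $K$ contains every word of length $d$. Since $xK=0$ for all $x$, the words of length $d+1$ vanish.

For $0<l<d$, the words of length $l$ lie in the sum of those $\wt A^{(\lambda)}$ for which $\lambda$ occurs in $A_l$. These sets of eigenvalues are disjoint and do not contain 1. Thus $\wt A$ is graded by length, with top component $K$. Identify $K$ with $\La$, compatibly with $w$. We obtain a form $\wt w$ lifting $w$. It is nondegenerate on $\wt A$, so the pairings $\wt A_l\times\wt A_{d-l}\to\La$ are perfect, and all $H_l(\wt w)$ have constant rank.

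It remains to prove that $\wt w$ is $\nu$-cyclic. It vanishes on $\wt A^{(\lambda)}$ for $\lambda\neq1$. So its Nakayama automorphism preserves each $\wt A^{(\lambda)}$, and has the form $x\mapsto\wt\nu(x)x$. This automorphism preserves $\wt w$. Hence $\wt\nu(s)=1$ whenever $w(s)\ne0$, and $\wt\nu/\nu$ is a homomorphism $\Gamma\to1+\m$. By (A2) it is trivial.

(ii) Both deformations are $\Gamma$-graded. Identify them with $A\ot\k[\varepsilon]$ as $\Gamma$-graded modules, matching the letters. An equivalence has the form $1+\varepsilon\psi$, where the coboundary of $\psi$ is the difference of the two multiplication cocycles. This difference has weight zero, so we may replace $\psi$ by its component of weight zero. The equivalence then rescales each letter. Its restriction to degree $d$ shows that the two forms agree up to these rescalings and a common factor. \qed

\subsection{The form of a configuration}
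Assume $\operatorname{char}\k\ne2$. Introduce the {\it core letters}
$$a_i,\ b_i\quad(i\in I),\qquad c_j,\ d_j\quad(j\in J),\qquad e_{ij},\ f_{ij}\quad((i,j)\notin Z).$$
Fix $i_0\in I$, and let $Y$ consist of $a_{i_0}$ and all the letters $b_i,c_j,e_{ij}$. Let $m$ be a large odd integer, and put $N=3^m+1$. For each $y\in Y$ add new letters $y_1,\dots,y_{m-1}$. Put $y_0=y$, and read these subscripts modulo $m$. Consider the words
\begin{align}
&a_ib_ic_jd_j&&(i\in I,\ j\in J),\label{w1}\\
&b_ic_je_{ij}f_{ij}&&((i,j)\notin Z),\label{w2}\\
&y_ry_ry_ry_{r+1}&&(y\in Y,\ r\in\Z/m).\label{w3}
\end{align}
The words (\ref{w1}) will carry the matrix $(p_{ij})$. The words (\ref{w2}) will allow the entries outside $Z$ to move, and the words (\ref{w3}) will keep $\nu$ fixed.

Let $L$ be the abelian group generated by the core letters, with the relations given by (\ref{w1}) and (\ref{w2}). In $L$ the element $g=a_i+b_i$ is independent of $i$, and
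\begin{equation}\label{eq6}
a_i=g-b_i,\qquad d_j=-g-c_j,\qquad f_{ij}=-b_i-c_j-e_{ij}.
\end{equation}
By the connectedness in Proposition \ref{staudt}(i), the relations (\ref{w1}) with $p_{ij}=0$ follow from the others. The set $Y$ is a basis of $L$, and the coordinates of a core letter lie in $\{0,1,-1\}$.

Let $\Gamma$ be the group defined by all letters and all three kinds of words. The relations (\ref{w3}) give $y_r=(-3)^ry$ and $Ny=0$. Hence $\Gamma=L/NL=(\Z/N)^Y$.

\begin{lem}\label{weights}
There are arbitrarily large odd $m$ such that $N$ is invertible in $\k$ and the following hold.

{\rm(i)} Distinct letters have distinct weights in $\Gamma$.

{\rm(ii)} The words of length $4$ and weight zero are the rearrangements of the words {\rm(\ref{w1})--(\ref{w3})}.

{\rm(iii)} Some character $\nu:\Gamma\to\k^\times$ is injective on the weights of words of length at most $4$.
\end{lem}
\proof An odd prime cannot divide both $3^m+1$ and $3^{m+2}+1$. So $N$ is invertible in $\k$ for infinitely many odd $m$.

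Consider a sum in $\Z/N$ of at most eight terms $\pm(-3)^r$ with $r\in\Z/m$. Two cyclically consecutive exponents are at least $m/8$ apart. After multiplication by a power of $-3$, all exponents therefore lie in $[0,7m/8]$. The sum is then an integer of absolute value at most $C=8\cdot3^{7m/8}$. For large $m$ we have $C<N$, with two consequences.
\begin{itemize}
\item[(a)] If the sum is nonzero in $\Z/N$, its order is at least $N/C$.
\item[(b)] Suppose that the sum is zero and has at most four terms. Then either the terms cancel in pairs, with equal exponents and opposite signs, or there are four terms of the same sign with exponents $r,r,r,r+1$.
\end{itemize}
For (b), note that the sum vanishes in $\Z$. So the signs of the terms of lowest exponent add up to $0$ or $\pm3$, which gives the two cases.

Every coordinate of a letter is $0$ or a term $\pm(-3)^r$. A nonzero exponent $r$ occurs in the coordinate $y$ only for the letter $y_r$, and then with positive sign. Now (i) follows from (b) and (\ref{eq6}).

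For (ii), first suppose that all four letters are core letters. Then their sum vanishes in $L$. Let $\alpha$ be the number of letters $a_i$ among them, and $\varphi$ the number of letters $f_{ij}$. By (\ref{eq6}) there are $\alpha$ letters $d_j$, $\varphi$ letters $e_{ij}$, and $\alpha+\varphi$ letters of each of the kinds $b_i$ and $c_j$. So $\alpha+\varphi=1$, and (\ref{eq6}) gives a rearrangement of (\ref{w1}) or (\ref{w2}).

Next suppose that some $y_{r'}$ with $r'\ne0$ occurs. In the coordinate $y$ its term cannot cancel in a pair. By (b), all four letters contribute positive terms to this coordinate, with exponents $r,r,r,r+1$. Besides the letters $y_0,\dots,y_{m-1}$, only a letter $a_i$ with $i\ne i_0$ can do so, and only when $y\in\{a_{i_0},b_{i_0}\}$. If such a letter occurred, the coordinate $b_i$ of the sum would lie between $-4$ and $-1$, which is impossible. So we have a rearrangement of (\ref{w3}).

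For (iii), the number of letters is $O(m)$. So there are $O(m^8)$ nonzero differences of weights of words of length at most 4. By (a), the proportion of characters which are trivial on a given difference is at most $C/N\le8\cdot3^{-m/8}$. For large $m$ some character is nontrivial on all of them. \qed

\medskip
Fix such $m$ and $\nu$. Let $w$ take the value $p_{ij}$ on (\ref{w1}) and the value 1 on (\ref{w2}) and (\ref{w3}). Each of these words has weight zero and four distinct rotations. So $w$ extends uniquely to a $\nu$-cyclic function supported on their rotations. Its group of weights is $\Gamma$, and it is admissible by Lemma \ref{weights}.

\subsection{The deformation ring}
We first determine the flat lifts.

\begin{lem}\label{flat}
A $\nu$-cyclic lift $\wt w$ of $w$ is flat if and only if

{\rm(i)} it is supported on the rotations of the words {\rm(\ref{w1})--(\ref{w3})}, and

{\rm(ii)} the matrix $\wt p_{ij}=\wt w(a_ib_ic_jd_j)$ has constant rank and vanishes on $Z$.
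\end{lem}
\proof Only $H_2(\wt w)$ matters. It splits into blocks according to the weight of the word indexing the row. Blocks of opposite weights are transposes of each other, up to nonzero scalars. Write $[x,x']$ for the set of words $\{xx',x'x\}$. By Lemma \ref{weights}(ii), the blocks are, up to transposition,
\begin{itemize}
\item[(a)] $[a_i,c_j]\times[b_i,d_j]$ and $[b_i,e_{ij}]\times[c_j,f_{ij}]$;
\item[(b)] $[b_i,c_j]\times([a_i,d_j]\cup[e_{ij},f_{ij}])$;
\item[(c)] $[c_j,e_{ij}]\times[b_i,f_{ij}]$ and $[y_r,y_r]\times[y_r,y_{r+1}]$;
\item[(d)] $\bigl(\bigcup_i[a_i,b_i]\bigr)\times\bigl(\bigcup_j[c_j,d_j]\bigr)$.
\end{itemize}
Entries involving $e_{ij}$ or $f_{ij}$ are absent when $(i,j)\in Z$.

Assume that $\wt w$ is flat. The blocks (a) are zero modulo $\m$, hence zero. So $\wt w$ vanishes on every word in which $a_i$ and $c_j$, or $b_i$ and $e_{ij}$, are cyclically adjacent. Up to rotation, the remaining rearrangements of (\ref{w1}) and (\ref{w2}) are these words themselves and their reversals
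$$c_jb_ia_id_j,\qquad c_jb_if_{ij}e_{ij}.$$

If $(i,j)\in Z$, the block (b) is zero modulo $\m$, hence zero. If $(i,j)\notin Z$, it has rank one. Its column $e_{ij}f_{ij}$ has a unit in the row $b_ic_j$ and a zero in the row $c_jb_i$. So the whole row $c_jb_i$ vanishes. In both cases $\wt w$ vanishes on the reversals. All rearrangements of (\ref{w3}) are rotations, so (i) holds. The block (d) is now $(\wt p_{ij})$ bordered by zeros, and (ii) follows.

Conversely, assume (i) and (ii). Each block in (a)--(c) is either zero, or has a single nonzero row, which contains a unit. The block (d) has constant rank by (ii). \qed

\begin{thm}\label{thmB}
The versal deformation ring of the local Frobenius algebra $A=A(w)$ is $\cO$.
\end{thm}
\proof A homomorphism $\phi:\cO\to\La$ gives a lifting of the configuration, and hence a matrix $(\wt p_{ij})$. Let $w_\phi$ be the flat lift with these values on (\ref{w1}) and with the value 1 on (\ref{w2}) and (\ref{w3}). We check the hypotheses of Lemma \ref{hull} for $\phi\mapsto A(w_\phi)$.

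Let $\wt w$ be any flat lift. By Lemma \ref{flat}, Remark \ref{matrix} and Proposition \ref{staudt}, it becomes some $w_\phi$ after multiplying its values on (\ref{w1}) by factors $\sigma_i\tau_j$, and its values on (\ref{w2}) and (\ref{w3}) by suitable factors. All these factors lie in $1+\m$. We show that this change is a rescaling $x\mapsto h(x)x$ of the letters.

For $y\in Y$, the $m$ products $h(y_r)^3h(y_{r+1})$ are prescribed. Eliminating $h(y_1),\dots,h(y_{m-1})$ leaves a single equation, which prescribes $h(y)^N$. It has a solution in $1+\m$. This determines $h$ on $Y$ and on all the letters $y_r$. Put $\lambda=h(a_{i_0})h(b_{i_0})/\sigma_{i_0}$, and define the remaining $h(a_i)$ and the $h(d_j)$ by
$$h(a_i)h(b_i)=\lambda\sigma_i,\qquad h(c_j)h(d_j)=\lambda^{-1}\tau_j.$$
Finally choose $h(f_{ij})$ to obtain the required factor on (\ref{w2}). By Proposition \ref{naka}(i), every deformation of $A$ is thus equivalent to some $A(w_\phi)$.

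Suppose that $\phi,\phi':\cO\to\k[\varepsilon]$ give equivalent deformations. By Proposition \ref{naka}(ii), their matrices differ by rescaling rows and columns. By Remark \ref{matrix} and Proposition \ref{staudt}, $\phi=\phi'$. \qed

\section{Rigid algebras}\label{s4}

\subsection{Obstructed deformations of rigid algebras}
We apply the two theorems to artinian rings.

\begin{cor}\label{cor1}
Let $r\ge1$ and $q\ge2$. There is a rigid algebra $A$ with $\dim HH^2(A,A)=r$, such that every nontrivial first order deformation extends to $\k[t]/(t^q)$, and none extends to $\k[t]/(t^{q+1})$. The closure of its orbit is a generically nonreduced component of $\Alg_n$, where $n=\dim A$. If $\operatorname{char}\k\ne2$, then $A$ can be chosen local and Frobenius.
\end{cor}
\proof Take $\cO=\k[t_1,\dots,t_r]/(t_1,\dots,t_r)^q$ in Theorem \ref{thmA} or Theorem \ref{thmB}, and use Lemma \ref{rigid}. A nonzero tangent vector of $\cO$ extends to $\k[t]/(t^q)$ and no further. By the smoothness of $\Hom(\cO_A,-)\to\Def_A$, the same holds for the corresponding deformation. \qed

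\subsection{Rigid nilpotent algebras}
For $\cO=\k$ there is a small local example. Its form is of the type which Artin and Schelter \cite{AS} call $E$.

\begin{exa}\label{ex8}
Assume $\operatorname{char}\k\ne3$, and let $\zeta$ be a primitive ninth root of unity. Take $d=3$ and letters $x,y,z$, with
$$\nu(x)=\zeta,\qquad\nu(y)=\zeta^7,\qquad\nu(z)=\zeta^4.$$
Let $w$ be the $\nu$-cyclic function with value 1 on $xxy$, $yyz$ and $zzx$, supported on their rotations. Then $\Gamma=\Z/9$, the letters have weights $1,7,4$, and $\nu$ is faithful. So $w$ is admissible. The algebra $A=A(w)$ has Hilbert function $(1,3,3,1)$.

A word of length 3 containing $\beta$ letters $y$ and $\gamma$ letters $z$ has weight $3+6\beta+3\gamma$. This is zero only for $(\beta,\gamma)=(1,0),(2,1),(0,2)$. So a flat lift is determined by its values on $xxy$, $yyz$ and $zzx$. Rescaling the letters acts on these three values through an integer matrix of determinant 9. Hence every flat lift is a rescaling of $w$. By Proposition \ref{naka}, $\cO_A=\k$. Thus $A$ is a local algebra of dimension 8 with $HH^2(A,A)=0$.
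\end{exa}

\begin{cor}\label{cor2}
In every characteristic there is a nonzero nilpotent algebra whose orbit is open in the variety of all associative algebras of the same dimension. In particular, it is not a degeneration of any algebra not isomorphic to it. If $\operatorname{char}\k\ne3$, there is such an algebra of dimension $7$.
\end{cor}
\proof Example \ref{ex8}, or Theorem \ref{thmB} in characteristic 3, provides a rigid local algebra $A$ of dimension $n>1$. Adjoining a unit defines a morphism $\Alg_{n-1}\to\Alg_n$. The preimage of the orbit of $A$ is open. The radical is the only ideal of codimension one in $A$, so this preimage is the orbit of $\rad A$. An open orbit cannot meet the closure of a different orbit. \qed

\begin{rem}
The local algebras above are not commutative, and the proof depends on their Nakayama automorphisms being nontrivial. Our results do not decide whether a commutative local artinian algebra other than $\k$ can be rigid among commutative algebras. Nor do they settle Vergne's conjecture for Lie algebras.
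\end{rem}

\begin{thebibliography}{HVZ}
\bibitem[AS]{AS} M. Artin, W. Schelter, Graded algebras of global dimension 3, Adv. Math. 66 (1987), 171--216.
\bibitem[BP]{BP} I. Bauer, R. Pignatelli, Rigid but not infinitesimally rigid compact complex manifolds, Duke Math. J. 170 (2021), 1757--1780.
\bibitem[Be]{Be} G. M. Bergman, The diamond lemma for ring theory, Adv. Math. 29 (1978), 178--218.
\bibitem[DV]{DV} M. Dubois-Violette, Multilinear forms and graded algebras, J. Algebra 317 (2007), 198--225.
\bibitem[G]{G} M. Gerstenhaber, On the deformation of rings and algebras, Ann. of Math. 79 (1964), 59--103.
\bibitem[GS]{GS} M. Gerstenhaber, S. D. Schack, Relative Hochschild cohomology, rigid algebras, and the Bockstein, J. Pure Appl. Algebra 43 (1986), 53--74.
\bibitem[GO]{GO} F. Grunewald, J. O'Halloran, Deformations of Lie algebras, J. Algebra 162 (1993), 210--224.
\bibitem[HVZ]{HVZ} J.-W. He, F. Van Oystaeyen, Y. Zhang, PBW deformations of Koszul algebras over a nonsemisimple ring, Math. Z. 279 (2015), 185--210.
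\bibitem[J]{J} J. Jelisiejew, Pathologies on the Hilbert scheme of points, Invent. Math. 220 (2020), 581--610.
\bibitem[KM]{KM} M. Kapovich, J. Millson, On representation varieties of Artin groups, projective arrangements and the fundamental groups of smooth complex algebraic varieties, Publ. Math. IH\'ES 88 (1998), 5--95.
\bibitem[Mn]{Mn} N. E. Mn\"ev, The universality theorems on the classification problem of configuration varieties and convex polytopes varieties, Lecture Notes in Math. 1346, Springer, 1988, 527--543.
\bibitem[Ri]{Ri} R. W. Richardson, On the rigidity of semi-direct products of Lie algebras, Pacific J. Math. 22 (1967), 339--344.
\bibitem[Sc]{Sc} M. Schlessinger, Functors of Artin rings, Trans. Amer. Math. Soc. 130 (1968), 208--222.
\bibitem[Su]{Su} M. Su\'arez-\'Alvarez, The action of the Nakayama automorphism of a Frobenius algebra on Hochschild cohomology, preprint.
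\bibitem[Va]{Va} R. Vakil, Murphy's law in algebraic geometry: badly-behaved deformation spaces, Invent. Math. 164 (2006), 569--590.
\bibitem[Ve]{Ve} M. Vergne, Cohomologie des alg\`ebres de Lie nilpotentes. Application \`a l'\'etude de la vari\'et\'e des alg\`ebres de Lie nilpotentes, Bull. Soc. Math. France 98 (1970), 81--116.
\end{thebibliography}

\end{document}
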